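# Normal affine varieties over finite fields are anabelian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isomorphism between the étale fundamental groups of two normal affine varieties of positive dimension over finite fields comes from an isomorphism of their perfections, unique up to Frobenius. This extends Tamagawa's theorem on affine curves to all dimensions.

## 1. Introduction

In this paper a *variety* is a connected normal affine scheme of positive dimension and of finite type over a finite field. We write $F$ for the $p$-th power map. The étale fundamental group does not distinguish $X$ from its perfection $X^{\rm perf}$, and $F$ induces its trivial outer automorphism.

**Theorem A.** *For all varieties $X$ and $Y$, the natural map*
$$\operatorname{Isom}(X^{\rm perf},Y^{\rm perf})/F^{\mathbb Z}\longrightarrow \operatorname{Isom}(\pi_1X,\pi_1Y)/\operatorname{Inn}(\pi_1Y)$$
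*is bijective.*

On the right we allow all isomorphisms of profinite groups. No compatibility with the ground fields is assumed. For example,
$$\operatorname{Out}\pi_1(\mathbb A^n_{\mathbb F_q})\cong \operatorname{Aut}\big(\mathbb F_q[x_1^{1/p^\infty},\dots,x_n^{1/p^\infty}]\big)/F^{\mathbb Z}.$$

**Previous results.**

- Tamagawa [T1] proved Theorem A for curves. Mochizuki [Mo] treated proper hyperbolic curves, Saïdi and Tamagawa [ST] prime-to-$p$ quotients, and Stix [St] curves over finitely generated fields.
- Injectivity in Theorem A is due to Tamagawa [T2]; see also Achinger and Stix [AS].
- In characteristic zero, higher-dimensional results are known for iterated fibrations in hyperbolic curves. See Schmidt and Stix [SS] and, for all such fibrations, Carlson [Ca].
- Carlson, Haine and Wolf [CHW] reconstruct schemes from the whole étale topos, over infinite finitely generated fields.
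- Achinger [Ac] proved that connected affine $\mathbb F_p$-schemes are $K(\pi,1)$ spaces. He suggested that a very strong form of Grothendieck's anabelian conjectures could therefore hold in characteristic $p$.

**What is new** is surjectivity in dimension at least two. To my knowledge it was open even for $X=Y=\mathbb A^2$.

**Method.** Our starting point is the argument by which Di Proietto, Tonini and Zhang prove Frobenius descent without properness [DTZ, Theorem 4.1 and Corollary 4.4]. Because the Moore matrix is invertible, the coordinates of an element over a finite field span the same space as its Frobenius twists. We apply this to the values of a function. If $a_1,\dots,a_M$ is an $\mathbb F_p$-basis of $\mathbb F_{p^M}$ and $g$ is any $\mathbb F_{p^M}$-valued function, then invertibility of $(a_i^{p^j})$ gives an equality of spans over $\overline{\mathbb F}_p$:
$$\langle \operatorname{Tr}(a_1g),\dots,\operatorname{Tr}(a_Mg)\rangle=\langle g,g^p,\dots,g^{p^{M-1}}\rangle. \tag{1}$$
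For a regular function $g$, these traces are values of Artin–Schreier characters, so $\pi_1$ sees them.

Sections 3 and 4 obtain a map on points from an isomorphism of groups. Section 5 bounds the ramification of the transported characters. Then (1) expresses each transported function through Frobenius twists of a fixed finite-dimensional space of regular functions. Section 6 shows that a ring of such functions is algebraic, up to one automorphism of $\overline{\mathbb F}_p$.

## 2. Preliminaries

We use the standard theorems of étale cohomology (finiteness, generic base change, duality, the trace formula, Grothendieck–Ogg–Shafarevich), Weil's theorem for curves, and the following results.

- **[Ac]** For a connected affine $\mathbb F_p$-scheme $Z$ and a finite local system $\mathcal F$, the natural map $H^*(\pi_1Z,\mathcal F)\to H^*(Z,\mathcal F)$ is an isomorphism.
- **Bertini [Jo, Théorème 6.3].** If $Z$ is geometrically irreducible and $Z\to\mathbb A^n$ has image of dimension at least two, then a general affine hyperplane has geometrically irreducible preimage.
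- **Finite generation** (see [Ka]). The unit group and the Picard group of a variety are finitely generated. We also use Rosenlicht's theorem that units modulo constants form a finitely generated group on an integral scheme of finite type over an algebraically closed field.

**Universal covers.** Put $k=\overline{\mathbb F}_p$. Let $\tilde X=\operatorname{Spec}\tilde A$ be a universal cover of $X$, with group $\Pi_X$. Identify the algebraic closure of $\mathbb F_p$ in $\tilde A$ with $k$. An element $\gamma$ acts on $k$ as $F^{\deg\gamma}$. This defines $\deg=\deg_X:\Pi_X\to\hat{\mathbb Z}$, with kernel $\Delta$.

An open subgroup $H$ with $\deg H=e\hat{\mathbb Z}$ gives a variety $X_H$ with constant field $\mathbb F_q$, where $q=p^e$. A bar denotes base change from the constant field to $k$.

The group $\Pi_X$ acts on $\tilde X(k)$ by $(\gamma a)(\gamma x)=\gamma(a(x))$, and $\Delta$ acts freely. We have $X_H(k)=\tilde X(k)/(H\cap\Delta)$. An element of $H$ of degree $e$ acts on this set as the $q$-Frobenius $\phi$. Every point of $\tilde X(k)$ above $X_H(\mathbb F_{q^m})$ is fixed by an element of $H$ of degree $em$.

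**Artin–Schreier characters.** Put $\wp(z)=z^p-z$. For $f\in\mathcal O(X_H)$ and $\wp(z)=f$, put $\chi_f(\gamma)=\gamma z-z$. This identifies $\mathcal O(X_H)/\wp\mathcal O(X_H)$ with $\operatorname{Hom}(H,\mathbb F_p)$. If $\gamma\in H$ has degree $M\in\mathbb Z_{>0}$ and fixes $x$, then
$$\chi_f(\gamma)=z(x)^{p^M}-z(x)=\operatorname{Tr}_{\mathbb F_{p^M}/\mathbb F_p}f(x). \tag{2}$$

**Some covers.** For distinct $a_1,\dots,a_N$, the well-known map
$$\mathbb A^1\setminus\{a_1,\dots,a_N\}\to\mathbb A^1,\qquad z\mapsto z+\textstyle\sum_i(z-a_i)^{-p} \tag{3}$$
is finite étale. Pull back a product of copies of $\mathbb G_m\to\mathbb A^1$ along a Noether normalization of $X$. This shows that $X_H$ has a finite surjection onto $\mathbb G_m^n$ for all sufficiently small $H$.

**Heights.** Choose a normal projective compactification $X^c$ over the constant field, and an ample effective Cartier divisor $D$ with complement $X$. For $a\in\mathcal O(\bar X)$, let $|a|$ be the least rational $N\ge0$ with $\operatorname{div}(a)+ND\ge0$, and put $|0|=0$. Heights take values in a discrete set and are Galois invariant. Functions of height at most $N$ form a finite-dimensional space, and those of height $0$ are constant.

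**Lemma 2.1.** *Let $h,h'\in\mathcal O(\bar X)^{\rm perf}$ be nonconstant. If $\sigma\in\operatorname{Aut}(k)$ and $h'=\sigma\circ h$ on $X(k)$, then $\sigma\in F^{\mathbb Z}$.*

*Proof.* We may assume that $h$ and $h'$ are regular. The image of $(h,h')$ is constructible and lies in the graph of $\sigma$. Its closure is therefore an irreducible curve whose two projections are purely inseparable. Hence some $\sigma F^j$ agrees with a Möbius transformation outside a finite set. That transformation is additive and multiplicative, so it is the identity. ∎

## 3. Recovering the degree

From now on we fix an isomorphism $\Pi_X\cong\Pi_Y$ and call both groups $\Pi$.

**Proposition 3.1.** *$X$ and $Y$ have the same characteristic, and $\deg_X=\deg_Y$.*

*Proof.* The group $\operatorname{Hom}(\Pi,\mathbb F_\ell)$ is finite for $\ell\ne p$. It is infinite for $\ell=p$, by (2) and the Chinese remainder theorem. This recovers $p$. Since $\hat{\mathbb Z}$ is torsion-free, we may now shrink $\Pi$ and assume that $X$ is finite over $\mathbb G_m^n$, where $n=\dim X$.

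*Step 1: the component at $\ell\neq p$.* Every eigenvalue of geometric Frobenius on $H^1(\bar X_H,\mathbb Q_\ell)$ is either a $q$-Weil number of weight one or $q$ times a root of unity. For curves this is Weil's theorem. In general, Bertini gives an irreducible curve whose preimage in the maximal elementary abelian $\ell$-cover of $\bar X_H$ is irreducible. Then $H^1(\bar X_H,\mathbb Q_\ell)$ injects into $H^1$ of the normalized curve.

In particular $\operatorname{Hom}(\Pi,\mathbb Q_\ell)$ is one-dimensional. So the $\ell$-components satisfy $\deg_Y=u\deg_X$ for some $u\in\mathbb Q_\ell^\times$.

Let $\Sigma_X$ be the set of $s\in\mathbb Q_\ell^\times$ such that $H^1(H,\exp(s\deg_X))\ne0$ for some open $H$ on which this character is defined. Then $\Sigma_X=u\Sigma_Y$. By Hochschild–Serre, $s\in\Sigma_X$ exactly when $es=\log_\ell\lambda$ for some $H$ and some eigenvalue $\lambda$ as above.

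Both $\mathbb G_m$ and the supersingular curve $z^p+z=x^{p+1}$ are finite étale over $\mathbb A^1$. Pulling them back along a nonconstant function on $Y$ shows that $\Sigma_Y$ contains $\log_\ell p$ and $\frac12\log_\ell p$. So some $X_H$ has eigenvalues $\lambda,\lambda'$ with
$$\log_\ell\lambda=eu\log_\ell p=2\log_\ell\lambda'.$$
Then $\lambda/\lambda'^2$ is a root of unity, so $\lambda$ has weight two. Thus $\lambda/q$ is a root of unity, and $u=1$.

*Step 2: the component at $p$.* Now $\delta=\deg_Y-\deg_X$ takes values in $\mathbb Z_p$. Suppose that $\delta\neq0$, say $\delta(\Pi)=p^a\mathbb Z_p$.

Let $r(H)$ be the rank of $\mathcal O(X_H)^\times$. By Kummer theory and finite generation, $r(H)=\dim H^1(H,p^{\deg_X})$ with $\mathbb Q_\ell$-coefficients, for every $\ell\ne p$. The same formula holds for $Y$. If $\ell\mid p^{p+1}-1$, the character $p^\delta:\Pi\to\mathbb Z_\ell^\times$ is trivial. So $r(H)$ is also the unit rank of $Y_H$.

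Next let $\ell$ divide the cyclotomic value $\Phi_{p^{a+1}}(p)$. Then $p$ has order $p^{a+1}$ modulo $\ell$, so $\eta=p^\delta$ has order $p$. Suppose $\eta|_H\ne1$, and put $H_0=H\cap\ker\eta$. In the representation $\mathcal O(X_{H_0})^\times\otimes\mathbb Q$ of $H/H_0$, the trivial character has multiplicity $r(H)$. The character $\eta^{-1}$ has multiplicity $\dim H^1(H,p^{\deg_Y})=r(H)$. By rationality, all nontrivial characters have equal multiplicity. Hence
$$r(H\cap\ker\eta)=p\,r(H)\qquad\text{whenever }\eta|_H\ne1. \tag{4}$$
We show that this is impossible. Let $W\to X$ be the cover defined by $\eta$.

Suppose $n\ge2$. We may make constant extensions of degree prime to $p$, and their union is an infinite field. A general linear form in Noether coordinates on $X$ therefore gives a surjection $\bar W\to\mathbb A^1_k$ with geometrically irreducible generic fibre. Let $c$ be the rank of units modulo constants on the reduced geometric generic fibre.

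Pull back a cover $C\to\mathbb A^1$ of the form (3), with the $a_i$ in such a constant extension. We get connected covers $W'\to X'$, and $X'$ has unit rank at least $N$. If a unit on $W'$ is constant on the geometric generic fibre, then a $p$-power of it comes from $k(C)$. By surjectivity it comes from a unit on $\bar C$. So $W'$ has unit rank at most $N+c$. This contradicts (4) when $N>c$.

Suppose $n=1$. The unit rank is the number of places at infinity minus one. So (4) says that exactly one place at infinity of $X_H$ is nonsplit in $X_{H\cap\ker\eta}$. Let $v$ be this place for $X$. There is a second place at infinity, since $X$ is finite over $\mathbb G_m$. By Riemann–Roch, $X$ has an Artin–Schreier cover that is ramified at the second place and split at $v$. This cover has at least $p$ nonsplit places, a contradiction. ∎

## 4. Recovering points

We adapt Tamagawa's point-counting argument [T1].

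**Proposition 4.1.** *Let $\gamma\in\Pi$ have degree $M\in\mathbb Z_{>0}$. Then $\gamma$ fixes at most one point of $\tilde X(k)$. If it fixes a point above the smooth locus $X^{\rm sm}$, then it fixes a point of $\tilde Y(k)$.*

*Proof.* Put $Q=p^M$. Let $H$ run through the open subgroups with $\gamma\in H$ and $\deg H=M\hat{\mathbb Z}$. Their intersection is $\overline{\langle\gamma\rangle}$, which meets $\Delta$ trivially. So the fixed set of $\gamma$ is $\varprojlim X_H(\mathbb F_Q)$.

Two fixed points would have distinct images in some $X_H(\mathbb F_Q)$. A function whose values at these images have different traces would contradict (2).

Suppose now that the unique fixed point lies above $X^{\rm sm}$. The sets $X_H(\mathbb F_Q)$ are finite and nonempty. By compactness, they consist of smooth points once $H$ is small. The trace formula for the dualizing complex then gives, with $n=\dim X$,
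$$\sum_i(-1)^i\operatorname{Tr}\big(\gamma\mid H^i(\bar X_H,\mathbb Q_\ell)\big)=Q^{-n}\,\#X_H(\mathbb F_Q)\ne0 .$$
By Achinger's theorem and Proposition 3.1, the left side is the same for $Y_H$. The trace formula on $Y_H$ expresses it as a sum over $Y_H(\mathbb F_Q)$, so that set is nonempty. Hence $\varprojlim Y_H(\mathbb F_Q)$ is nonempty. ∎

Two elements of positive integer degree that fix the same point have a common positive power, because $\Delta$ acts freely. Proposition 4.1 therefore defines an injective $\Pi$-equivariant map
$$\beta:\tilde X^{\rm sm}(k)\to\tilde Y(k).$$

## 5. Betti numbers bound ramification

Fix $\ell\ne p$ and write $b_i(Z)=\dim H^i(Z,\mathbb F_\ell)$. Put $C=\mathbb A^1\setminus\{0,1\}$.

**Lemma 5.1.** *Let $Z\to C^r$ be a morphism of finite type over an algebraically closed field of characteristic $p$, with geometric generic fibre $Z_{\bar\eta}$. Then $b_i(Z_{\bar\eta})\le b_{i+r}(Z)$.*

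*Proof.* By induction we may assume $r=1$. Let $\mathcal F$ be the $i$-th higher direct image of $\mathbb F_\ell$. Its generic rank is $\rho=b_i(Z_{\bar\eta})$. Since $C$ has cohomological dimension one, $H^1(C,\mathcal F)$ injects into $H^{i+1}(Z,\mathbb F_\ell)$.

Dividing $\mathcal F$ by its sections with finite support does not change $H^1$, and it makes all stalks have dimension at most $\rho$. Grothendieck–Ogg–Shafarevich then gives $\chi(C,\mathcal F)\le\rho\chi(C)=-\rho$. So $\dim H^1(C,\mathcal F)\ge\rho$. ∎

Write $Z_f$ for the cover $z^p-z=f$ of a scheme $Z$.

**Proposition 5.2.** *Let $X=\operatorname{Spec}A$ be a variety with constant field $\mathbb F_q$ and a finite surjection onto $\mathbb G_m^n$. Put $A_m=A\otimes_{\mathbb F_q}\mathbb F_{q^m}$. Let $\Sigma\subset\mathcal O(\bar X)$ be a set such that*
$$\sup_{f\in\Sigma}b_n(X'_f)<\infty\quad\text{for every finite étale }X'\to\bar X.$$
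*Then there is $N$ such that, for all $m$, every $f\in\Sigma\cap A_m$ is congruent modulo $\wp(A_m)$ to an element of height at most $N$.*

*Proof.* Take for $X^c$ the normalization of $(\mathbb P^1)^n$ in $X$, and for $D$ the pullback of the boundary of $\mathbb G_m^n$. Define $|df|$ by pole orders along the components of $D_k$, as for functions. We may replace $\Sigma$ by $\Sigma+\wp\,\mathcal O(\bar X)$. All constants below are independent of $f$ and $m$.

*Step 1: $|df|\le|f|/p+O(1)$ for $f\in\Sigma$.*

Let $E$ be a component of $D_k$. Its generic point lies in an affine open $X^+\supset\bar X$ of $X^c_k$, namely the preimage of a copy of $\mathbb G_m^{n-1}\times\mathbb A^1$. Choose $y_1,\dots,y_{n-1},s\in\mathcal O(X^+)$ that are étale coordinates at a general point of $E$, with $s$ a local equation of $E$.

Put $h_0=(y_1,\dots,y_{n-1})$. For $1\le i<n$, obtain $h_i$ from $h_0$ by replacing $y_i$ with $y_i-s$. The derivations
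$$\partial_0=\partial/\partial s,\qquad \partial_i=\partial/\partial s+\partial/\partial y_i$$
form a basis of the tangent sheaf at the generic point of $E$. They satisfy $\partial_ih_i=0$ and $\partial_is=1$. It suffices to bound the pole of each $\partial_if$.

Let $Z$ be the geometric generic fibre of $h_i:\bar X\to\mathbb A^{n-1}$. It is a curve over an algebraically closed field $\Omega$. Let $X'$ be the pullback along $h_i$ of the cover $C^{n-1}\to\mathbb A^{n-1}$ given by (3). The geometric generic fibre of $X'_f\to C^{n-1}$ is $Z_f$. By Lemma 5.1, $b_1(Z_f)$ is bounded. Since $H^1$ of a curve surjects onto $H^1$ of its normalization, the components of $Z_f$ have bounded geometric genus.

Above the generic point of $E$, the corresponding fibre of $X^+$ has a smooth point with local parameter $s$. Expansion at this point embeds $k(X)$ in $\Omega((s))$. The embedding preserves the order along $E$ and turns $\partial_i$ into $d/ds$.

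In $\Omega((s))$, write $f=f_0+w^p-w$, where the pole order $j$ of $f_0$ is zero or prime to $p$. If $j>0$, Riemann–Hurwitz gives a component of $Z_f$ of genus at least $(p-1)(j-1)/2$. So $j$ is bounded. The pole order of $w$ is at most $\max(\operatorname{pole}_Ef,\,j)/p$. Since $\partial_if=df_0/ds-dw/ds$, we get
$$\operatorname{pole}_E(\partial_if)\le\operatorname{pole}_E(f)/p+j+1.$$

*Step 2: for each $f\in A_m$ there is $f'\in A_m$ with $df'=df$ and $|f'|\le|df|+O(1)$.*

Let $\Omega^{[1]}$ be the reflexive hull of $\Omega^1_{X^c}$, and put $M_N=H^0(X^c,\Omega^{[1]}(ND))$. Let the section ring of $D$ act on $\bigoplus_{N\ge0}M_N$ through $p$-th powers. This is a finite module over a noetherian ring. Since $a^p\,df=d(a^pf)$, the sum $\bigoplus_N(M_N\cap dA)$ is a submodule. Choose homogeneous generators $df_1,\dots,df_r$ of it.

Every element of $M_N\cap dA$ is then $d(\sum a_i^pf_i)$ with $p|a_i|\le N$. So $M_N\cap dA\subset d\,H^0(X^c,\mathcal O((N+c)D))$ for a fixed $c$. This inclusion of $\mathbb F_q$-vector spaces persists after tensoring with $\mathbb F_{q^m}$.

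*Step 3.* Choose $f\in\Sigma\cap A_m$ of minimal height in its class modulo $\wp(A_m)$. Take $f'$ as in Step 2. Since $d(f-f')=0$ and $A_m$ is normal, we have $f=f'+w^p$ with $w\in A_m$. By Step 1, both $f'$ and $w$ have height at most $|f|/p+O(1)$. But $f\equiv f'+w$ modulo $\wp(A_m)$. Minimality gives $|f|\le|f|/p+O(1)$, so $|f|$ is bounded. ∎

## 6. A descent theorem for rings of functions

Let $U$ be a smooth variety with constant field $\mathbb F_q$. View $R=\mathcal O(\bar U)$ as a ring of functions on $U(k)$, and put $ta=a\circ\phi$. The map $t$ is $k$-linear and injective, and its image is the subring of $q$-th powers. Fix a height on $R$ and put $R_N=\{a:|a|\le N\}$. Then $|ta|=q|a|$.

Say that $g:U(k)\to k$ has *bounded expansions* if there is a finite-dimensional $V\subset R$ such that, for every $m\geq1$, the function $g$ agrees on $U(\mathbb F_{q^m})$ with an element of $V+tV+\dots+t^{m-1}V$.

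**Theorem B.** *Let $\mathcal B$ be a ring of functions $U(k)\to k$. Suppose that each $g\in\mathcal B$ has bounded expansions and satisfies $g\circ\phi=g^q$. Then there is $\sigma\in\operatorname{Gal}(k/\mathbb F_q)$ such that $\sigma^{-1}\circ g\in\mathcal O(U)^{\rm perf}$ for all $g\in\mathcal B$.*

The main point is that products of distant Frobenius twists remain independent on $U(\mathbb F_{q^m})$, uniformly in $m$. We prove this with traces of Cartier-linear operators, a tool that goes back to Dwork; compare Anderson [An].

### Digits and operators

Choose increasing complements to $R_N\cap tR=tR_{N/q}$ in $R_N$, as $N$ runs through the possible heights. Let $P$ be their union. Induction on the height gives
$$R=k\oplus\bigoplus_{j\ge0}t^jP .$$
If $a=c+\sum t^jv_j$ with $c\in k$ and $v_j\in P$, we call $v_j$ the $j$-th *digit* of $a$.

An *operator of level $L$* is a $k$-linear map $\theta:R\to R$ with $\theta(t^La\cdot b)=a\,\theta(b)$. Multiplications have level $0$, and levels add under composition.

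The graded ring $\bigoplus_{N\in\mathbb N}R_N$ is finite over its $q^L$-th powers. So there are $b_1,\dots,b_r$ such that every $b\in R$ equals $\sum t^L(a_i)b_i$ with $q^L|a_i|\le|b|+1$. Hence each operator of level $L$ satisfies
$$|\theta b|\le q^{-L}|b|+O_\theta(1). \tag{5}$$

For $\theta$ of positive level, the trace of $\theta$ on $R_N$ is therefore defined and independent of $N\gg0$. Call it $\operatorname{tr}\theta$. It can be computed on any $\theta$-stable $R_N$ outside which $\theta$ strictly lowers heights.

If $\theta\theta'$ has positive level, then $\operatorname{tr}(\theta\theta')=\operatorname{tr}(\theta'\theta)$. Indeed, (5) gives arbitrarily large $N,N'$ with $\theta'R_N\subset R_{N'}$ and $\theta R_{N'}\subset R_N$.

**Lemma 6.1.** *If $\theta$ has level $m\ge1$ and $h\in R$ vanishes on $U(\mathbb F_{q^m})$, then $\operatorname{tr}(\theta\circ h)=0$.*

*Proof.* The fixed scheme of $\phi^m$ is reduced. So $h$ is a sum of elements $(t^ma-a)b$. For each of these, $\theta\circ(t^ma-a)b=a\circ(\theta\circ b)-(\theta\circ b)\circ a$ has trace zero. ∎

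Let $R^{(L)}$ denote $R$ as a module over itself through $t^L$. It is finite projective, because $U$ is smooth.

**Lemma 6.2.** *Let $E\subset R$ be finite-dimensional. For all large $L$, the map $R\otimes_kE\to R^{(L)}$ is split injective. In particular, every $k$-linear map $E\to k$ extends to an operator of level $L$.*

*Proof.* The conditions $e\in\mathfrak m_x^j$ define decreasing closed subsets of $\bar U\times\mathbb P(E)$ with no common closed point. So nonzero elements of $E$ have bounded order of vanishing. The fibre of $R^{(L)}$ at $\phi^Lx$ surjects onto $R/\mathfrak m_x^{q^L}$. For large $L$ our map is thus injective on all closed fibres, hence split. ∎

For $E=k$ this proof works with $L=1$. Fix an operator $\psi$ of level $1$ with $\psi(1)=1$.

The next lemma constructs operators that read a single digit.

**Lemma 6.3.** *Let $V\subset P$ and $W\subset R$ be finite-dimensional, with $1\in W$. There are integers $0\le\kappa<L$ and, for each $\lambda\in V^*$, an operator $\theta_\lambda$ of level $L$ such that for all $j\ge0$ and $v\in V$,*
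$$\theta_\lambda(W)=0,\qquad\theta_\lambda(W\cdot t^jV)\subset k,\qquad\theta_\lambda(t^jv)=\delta_{j\kappa}\lambda(v).$$

*Proof.* Choose $L_0$ such that Lemma 6.2 applies to $W$ at all levels $\ge L_0$. Take $\rho$ of level $L_0$ with $\rho(W)\subset k$ and $\rho(1)=1$. The map $t^{L_0}\rho$ is the identity on $t^{L_0}R$. Choose $\kappa\ge L_0$ so large that the $\kappa$-th digit vanishes on $t^{L_0}\rho(t^jV)$ for all $j<L_0$.

Extend $\lambda$ to $P$, and define
$$\Lambda(a)=\lambda\big(\kappa\text{-th digit of }t^{L_0}\rho(a)\big).$$
Then $\Lambda(t^jv)=\delta_{j\kappa}\lambda(v)$. Moreover $\Lambda$ kills the span $J$ of $W\cdot t^{\kappa+1}R$, because $t^{L_0}\rho$ maps $J$ into $t^{\kappa+1}R$.

By Lemma 6.2, $J$ is a direct summand of $R^{(\kappa+1)}$. So it is the common kernel of finitely many operators $\theta_i$ of level $\kappa+1$. On the finite-dimensional space $E=\sum_{j\le\kappa}W\cdot t^jV$, we can therefore write $\Lambda=\sum\lambda_i\circ\theta_i$, where the $\lambda_i$ are linear forms on $\sum_i\theta_i(E)$.

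Extend the $\lambda_i$ to operators $\theta_i'$ of a common level, which can be chosen independently of $\lambda$. Then $\theta_\lambda=\sum\theta_i'\theta_i$ kills $J$ and agrees with $\Lambda$ on $E$. Since $J$ contains $W$ and $W\cdot t^jV$ for $j>\kappa$, all three properties follow. ∎

### Independence of distant twists

On $U(\mathbb F_{q^m})$ the map $t^m$ is the identity. An *expansion modulo $m$* is an expression
$$c+\sum_{j\in\mathbb Z/m}t^jv_j\qquad(c\in k,\ v_j\in P),$$
viewed as a function on that set. We again call the $v_j$ its digits. Distances in $\mathbb Z/m$ are cyclic.

**Proposition 6.4.** *Let $V\subset P$ be finite-dimensional. There is an integer $K$ such that the following hold for all $m>K$ and all expansions modulo $m$ with digits in $V$.*

1. *The digits are determined by the function.*
2. *Suppose that the product of two such expansions, with digits $v_j$ and $v'_j$, equals a third as a function. Then*
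$$v_i\otimes v'_j+v'_i\otimes v_j=0\quad\text{in }V\otimes_kV\quad\text{whenever }\operatorname{dist}(i,j)>K.$$

*Proof.* We first choose the constants. By (5), there is $c_0\ge0$ with $|\psi(ab)|\le q^{-1}|b|+c_0$ whenever $a$ is a product of at most two elements of $V$. Here the empty product is $1$. Any composite $T$ of $r$ such operators $\psi\circ a$ satisfies $|Tb|\le q^{-r}|b|+2c_0$.

Fix an integer $N\ge2c_0+1$, and apply Lemma 6.3 with $W=R_N$. Let $\lambda$ range over a basis of $V^*$. Consider the operators $S=\theta_\lambda\circ h$, where $h$ is a product of at most two elements of $\bigcup_{j<L}t^jV$. They satisfy $|Sb|\le|b|+c_1$ for a fixed $c_1$.

Choose $r_0\ge1$ with $q^{-r_0}(N+c_1)<1$, and put $K=L+r_0$. For $r\ge r_0$, every composite $TS$ maps $W$ into $W$ and strictly lowers heights outside $W$.

We prove (2). Composing with a power of $\phi$ rotates the digits. So we may assume that $i=\kappa$ and $j=s+\kappa$, with $K<s<m-K$. For $\lambda,\lambda'$ in our basis, consider the operator of level $m$
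$$\Theta=\psi^{m-s-L}\,\theta_{\lambda'}\,\psi^{s-L}\,\theta_\lambda .$$

Let $h$ be a product of at most two factors $t^av$, with $0\le a<m$ and $v\in V$. Sort the factors by the intervals $[0,L)$, $[L,s)$, $[s,s+L)$ and $[s+L,m)$, writing $h=h_1\cdot t^Lh_2\cdot t^sh_3\cdot t^{s+L}h_4$. Then $\Theta\circ h=T_2S_2T_1S_1$, where
$$S_1=\theta_\lambda\circ h_1,\quad T_1=\psi^{s-L}\circ h_2,\quad S_2=\theta_{\lambda'}\circ h_3,\quad T_2=\psi^{m-s-L}\circ h_4 .$$
Both $T_1S_1$ and $T_2S_2$ are of the type above. So the trace can be computed on $W$.

If $h$ has no factor in $[0,L)$, then $S_1W=0$. If it has none in $[s,s+L)$, then $S_2W=0$. In either case the trace is zero.

Otherwise $h=t^av\cdot t^bv'$, with $a$ in the first of these two intervals and $b$ in the second. Then $S_1$ and $S_2$ map $W$ into $k$, and $T_1(1)=T_2(1)=1$. So
$$\operatorname{tr}(\Theta\circ h)=S_1(1)S_2(1)=\delta_{ai}\,\delta_{bj}\,\lambda(v)\lambda'(v').$$

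Now apply Lemma 6.1 to the product of the first two expansions minus the third. We obtain $\lambda(v_i)\lambda'(v'_j)+\lambda(v'_i)\lambda'(v_j)=0$, which proves (2).

For (1), use $\Theta=\psi^{m-L}\theta_\lambda$. The same computation gives $\operatorname{tr}\Theta=0$ and $\operatorname{tr}(\Theta\circ t^av)=\delta_{a\kappa}\lambda(v)$. So an expansion of the zero function has $v_\kappa=0$. By rotation, all its digits vanish. ∎

### Proof of Theorem B

Let $g\in\mathcal B$ be nonconstant. Expand the spaces in the definition of bounded expansions into digits. This gives a finite-dimensional $V\subset P$ such that $g$ and $g^{1+q}$ have expansions modulo every $m$ with digits in $V$. Take $K$ from Proposition 6.4.

For $m>K$, let $v^{(m)}_j$ be the digits of $g$. By uniqueness,
$$v_j^{(m)}=\sum_{\substack{j'\in\mathbb Z/m'\\ j'\equiv j\ (m)}}v_{j'}^{(m')}\qquad\text{for }m\mid m'. \tag{6}$$
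Since $g$ is nonconstant, $v^{(m_0)}\ne0$ for some $m_0>K$. From now on let $m>4K+2$ be a multiple of $pm_0$, and write $v_j=v_j^{(m)}$. By (6), the $v_j$ are not all zero.

The function $g^q=g\circ\phi$ has digits $v_{j-1}$. Proposition 6.4, applied to $g\cdot g^q$, gives
$$v_i\otimes v_{j-1}=-v_{i-1}\otimes v_j\qquad\text{for }\operatorname{dist}(i,j)>K. \tag{7}$$

Suppose that all $v_i$ are nonzero. Then (7) gives scalars $c_i$ with $v_{i-1}=c_iv_i$, and $c_i=-c_j$ when $\operatorname{dist}(i,j)>K$. Any two indices are both at distance greater than $K$ from some third index. So all $c_i$ equal one scalar $c$, and $c^m=1$. In characteristic $p$ this forces $c^{m/p}=1$. The digits thus have period $m/p$, and (6) gives $v^{(m/p)}=0$. This contradicts $v^{(m_0)}\ne0$.

Hence $v_i\ne0=v_{i-1}$ for some $i$. By (7), the nonzero digits then lie among $2K+1$ consecutive residues.

For each $m$, consider the set of $\nu\in\mathbb Z/m$ such that $v^{(m)}$ is supported in $\nu+[0,2K]$. These sets are finite and nonempty, and by (6) they form an inverse system. Choose $\nu\in\hat{\mathbb Z}$ in the limit. By (6) again, $w_j=v^{(m)}_{\nu+j}$ is independent of $m$ for $0\le j\le2K$. Therefore, on all of $U(k)$,
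$$g=h\circ\phi^\nu,\qquad h=\text{const}+\sum_{j=0}^{2K}t^jw_j\in R .$$
The identity $h\circ\phi=h^q$ shows that $h\in\mathcal O(U)$. So $g=\sigma_\nu\circ h$, where $\sigma_\nu$ is the $\nu$-th power of the $q$-Frobenius of $k$.

Finally, let $g'\in\mathcal B$ be another nonconstant function, with exponent $\nu'$. Suppose $\nu-\nu'\notin\mathbb Z$. As $m$ runs through the factorials, the nonempty digit supports of $g$ and $g'$ move arbitrarily far apart. The digit support of $g+g'\in\mathcal B$ then has unbounded diameter, contrary to what we have just proved. Hence $\nu-\nu'\in\mathbb Z$, and $\sigma=\sigma_\nu$ works for all of $\mathcal B$. If $\mathcal B$ consists of constants, take $\sigma=1$. ∎

## 7. Proof of Theorem A

Write $\tilde X=\operatorname{Spec}\tilde A$ and $\tilde Y=\operatorname{Spec}\tilde B$.

*Step 1: transported functions have bounded expansions.* Let $H\subset\Pi$ be an open subgroup such that $X_H$ has a finite surjection onto $\mathbb G_m^n$. Put $A=\mathcal O(X_H)$, and let $\mathbb F_q$ be the common constant field of $X_H$ and $Y_H$. The map $\beta$ of Section 4 descends to an injection $X_H^{\rm sm}(k)\to Y_H(k)$ that commutes with $\phi$.

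Fix $b\in\mathcal O(Y_H)$ and put $g=b\circ\beta$. Then $g\circ\phi=g^q$. For $m\geq 1$ and $a\in\mathbb F_{q^m}$, the character $\chi_{ab}$ is defined on the subgroup of $H$ that corresponds to the constant extension of degree $m$. It equals $\chi_{f_{m,a}}$ for some $f_{m,a}\in A_m$. By (2), with traces taken to $\mathbb F_p$,
$$\operatorname{Tr}(a\,g(x))=\operatorname{Tr}f_{m,a}(x)\qquad\text{for }x\in X_H^{\rm sm}(\mathbb F_{q^m}). \tag{8}$$

Let $X'\to\bar X_H$ be finite étale, and let $Y'\to\bar Y_H$ be the corresponding cover. By Achinger's theorem,
$$b_n(X'_{f_{m,a}})=b_n(Y'_{ab}).$$
The $Y'_{ab}$ are the fibres of one family of finite type over the $a$-line. Their Betti numbers are bounded, by generic base change. By Proposition 5.2, we may therefore choose all $f_{m,a}$ of height at most some $N$.

Let $V\subset\mathcal O(\bar X_H)$ be the space of functions of height at most $qN$. The right side of (8) is the sum of the $f_{m,a}^{p^i}$ for $p^i<q^m$, so it lies in $\sum_{j<m}t^jV$. By the Moore identity (1), the restriction of $g$ to $X_H^{\rm sm}(\mathbb F_{q^m})$ is a $k$-linear combination of the left sides of (8). So $g$ has bounded expansions on every nonempty affine open $U\subset X_H^{\rm sm}$.

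*Step 2: a ring homomorphism.* For each such pair $(H,U)$, Theorem B gives $\sigma\in\operatorname{Aut}(k)$ with
$$\sigma^{-1}\circ b\circ\beta\in\mathcal O(U)^{\rm perf}\qquad\text{for all }b\in\mathcal O(Y_H).$$
Some of these functions are nonconstant, since $\beta$ is injective. Compare two pairs $(H,U)$ through a common refinement. Lemma 2.1 shows that their automorphisms agree modulo $F^{\mathbb Z}$. So one $\sigma$ works for all pairs.

By normality, $\mathcal O(X_H^{\rm sm})=\mathcal O(X_H)$. We therefore obtain a ring homomorphism
$$\tau:\tilde B^{\rm perf}\to\tilde A^{\rm perf},\qquad\tau(b)=\sigma^{-1}\circ b\circ\beta .$$
It is $\Pi$-equivariant, because $\beta$ is equivariant and $\operatorname{Aut}(k)$ is abelian. By symmetry, there is also an equivariant homomorphism $\tau'$ in the opposite direction.

*Step 3: every $\Pi$-equivariant ring endomorphism $\epsilon$ of $\tilde A^{\rm perf}$ lies in $F^{\mathbb Z}$.* The map $\epsilon$ restricts to an automorphism $\sigma_0$ of $k$. Let $x\in\tilde X(k)$. Every element of $\Pi$ that fixes $x$ also fixes the point $\sigma_0^{-1}\circ x\circ\epsilon$. By Proposition 4.1 the two points coincide. So $\epsilon(a)=\sigma_0\circ a$ as functions, for all $a$. Lemma 2.1, applied on a suitable $X_H$, gives $\sigma_0=F^j$ with $j\in\mathbb Z$. Hence $\epsilon=F^j$.

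*Conclusion.* By Step 3 and its analogue for $Y$, both $\tau\tau'$ and $\tau'\tau$ are powers of Frobenius. So $\tau$ is an equivariant isomorphism. Taking $\Pi$-invariants gives an isomorphism $X^{\rm perf}\cong Y^{\rm perf}$ that induces the given isomorphism of groups. This proves surjectivity.

Suppose that two isomorphisms of perfections induce the same outer isomorphism. They have lifts to the universal covers that induce the same isomorphism of groups. By Step 3, these lifts differ by a power of $F$. This proves injectivity. ∎

## References

- [Ac] P. Achinger, *Wild ramification and $K(\pi,1)$ spaces*, Invent. Math. 210 (2017), 453–499.
- [AS] P. Achinger, J. Stix, *Topological rigidity of maps in positive characteristic and anabelian geometry*, arXiv:2310.11591.
- [An] G. Anderson, *An elementary approach to $L$-functions mod $p$*, J. Number Theory 80 (2000).
- [Ca] M. Carlson, *Elementary anabelian varieties are anabelian*, arXiv:2604.24898.
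- [CHW] M. Carlson, P. Haine, S. Wolf, *Reconstruction of schemes from their étale topoi*, arXiv:2407.19920.
- [DTZ] V. Di Proietto, F. Tonini, L. Zhang, *Drinfeld–Lau descent over fibered categories*, arXiv:2012.14075.
- [Jo] J.-P. Jouanolou, *Théorèmes de Bertini et applications*, Birkhäuser, 1983.
- [Ka] B. Kahn, *Sur le groupe des classes d'un schéma arithmétique*, Bull. Soc. Math. France 134 (2006).
- [Mo] S. Mochizuki, *Absolute anabelian cuspidalizations of proper hyperbolic curves*, J. Math. Kyoto Univ. 47 (2007).
- [SS] A. Schmidt, J. Stix, *Anabelian geometry with étale homotopy types*, Ann. of Math. 184 (2016).
- [ST] M. Saïdi, A. Tamagawa, *A prime-to-$p$ version of the Grothendieck anabelian conjecture for hyperbolic curves over finite fields of characteristic $p>0$*, arXiv:0801.1452.
- [St] J. Stix, *Affine anabelian curves in positive characteristic*, Compositio Math. 134 (2002), 75–85.
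- [T1] A. Tamagawa, *The Grothendieck conjecture for affine curves*, Compositio Math. 109 (1997), 135–194.
- [T2] A. Tamagawa, *Fundamental groups and geometry of curves in positive characteristic*, in *Arithmetic fundamental groups and noncommutative algebra*, Amer. Math. Soc., 2002, 297–333.
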